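\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{booktabs}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Explicit $K_4$-Free Graphs with Independence Number\\ Below the Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lower bound on the Ramsey number $r(4,t)$ is witnessed by a large graph with no clique of size $4$ and no independent set of size $t$. It is known that $r(4,t)=t^{3-o(1)}$, but the proof samples the graph at random, and no efficient way to check the outcome is known. Explicit constructions have not passed $t^2$, which is the classical upper bound on the smaller number $r(3,t)$. In this work we pass that threshold. For every $\ep>0$ we give a \emph{deterministic polynomial-time} algorithm that outputs a $K_4$-free graph on $n$ vertices with independence number at most $n^{6/13+\ep}$. Hence $r(4,t)\ge t^{13/6-\ep}$ holds constructively. This improves the exponent $8/5$ of Kostochka, Pudl\'ak and R\"odl, and exceeds the limit $5/3$ of the usual eigenvalue bound for pseudorandom graphs. Our graphs are assembled from blow-ups of a $C_4$-free expander, one for each level of a binary tree, and a condenser decides how the blow-ups are placed.
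\end{abstract}

\section{Introduction}

In Ramsey theory, the number $r(s,t)$ is the least $n$ such that every graph on $n$ vertices contains a clique $K_s$ or an independent set of size $t$. To bound it from below, one has to exhibit a $K_s$-free graph $G$ whose independence number $\alpha(G)$ is small compared with its order. In the \emph{off-diagonal} variant, $s$ is fixed and $t$ grows. The bounds then have the form $t^a$, up to lower-order factors, and the objective is to make the \emph{exponent} $a$ as large as possible.

If randomness is allowed, the right exponent is $s-1$~\cite{Kim,MV,Bradac}. Much less is known when the graph must be \emph{explicit}, that is, produced by a deterministic algorithm in time polynomial in the number of vertices. The absence of $K_s$ is easy to check. The difficulty is to rule out exponentially many potential independent sets without a union bound.

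This paper concerns $s=4$, where the exponent $2$ is a natural threshold. Since $r(3,t)\le\binom{t+1}{2}$~\cite{ES}, every triangle-free graph has an independent set of size $\Omega(\sqrt n)$. So a construction with a larger exponent must contain triangles in all large vertex sets, while none of these triangles extends to a $K_4$. It also cannot be analyzed by applying the expander mixing lemma to the final graph, as we recall in Section~\ref{sec:related}. We ask whether explicit $K_4$-free graphs with $\alpha(G)\le n^{1/2-c}$ exist for some $c>0$, and we show that they do.

\subsection{Our results}

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
Source & Explicit & Independence number & Exponent for $r(4,t)$\\
\midrule
Alon~\cite{Alon} (triangle-free) & yes & $O(n^{2/3})$ & $3/2$\\
Kostochka, Pudl\'ak, R\"odl~\cite{KPR} & yes & $O(n^{5/8})$ & $8/5$\\
{\bf Theorem~\ref{thm:main}} & {\bf yes} & $n^{6/13+\ep}$ & $13/6-\ep$\\
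\midrule
Spencer~\cite{Spencer} & no & $n^{2/5+o(1)}$ & $5/2$\\
Mattheus, Verstraete~\cite{MV} & no & $n^{1/3+o(1)}$ & $3$ (optimal)\\
\bottomrule
\end{tabular}
\caption{\label{tab}Constructions of $K_4$-free graphs on $n$ vertices. Here $\ep$ is an arbitrarily small positive constant.}
\end{table}

To our knowledge, the following theorem gives the first constructive lower bound on $r(4,t)$ with an exponent above $2$. It does not reach the optimal exponent $3$; see Table~\ref{tab}.

\paragraph{Main result -- A super-quadratic constructive bound.}

\begin{theorem}\label{thm:main}
For every $\ep>0$ there is a deterministic algorithm that, given a sufficiently large integer $n$, runs in time polynomial in $n$ and outputs a $K_4$-free graph $G$ on $n$ vertices with
\[
\alpha(G)\le n^{6/13+\ep}\ .
\]
\end{theorem}

\paragraph{Excluding cliques.}
The vertices are the leaves of a binary tree. For each level of the tree, every vertex receives a \emph{label}, which is a vertex of a smaller $C_4$-free \emph{host} graph. Two vertices are \emph{linked} if their labels are adjacent at the level where their paths separate.

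Four leaves first separate either as $2+2$ or as $1+3$. If all six pairs are linked, then in the first case two of the leaves have equal labels. In the second case, two of them have labels that are equal, or have a common neighbor, at each of two levels. We \emph{block} all pairs of these kinds. The linked pairs that are not blocked then form a $K_4$-free graph, whatever the labels are.

\paragraph{Excluding independent sets.}
Suppose that the host has $M$ vertices, degree $d$ and second eigenvalue $O(\sqrt d)$, and ignore factors $n^{\ep}$. Two sets of $K=M/\sqrt d$ host vertices span a bipartite graph of average degree $\sqrt d$. We choose the labels so that any $K$ vertices of the large graph have essentially distinct labels at some level where they separate. Vertices with a common label may be independent, so we need $n/M\le K$.

It remains to see that the links found in this way are not all blocked. The graph of pairs that are both linked and blocked has degree $\Delta=n(d/M)(d^2/M)^2$. We arrange that its average degree on any $K$ vertices is at most about $\sqrt\Delta$, so we need $\Delta\le d$. Both requirements hold with equality for
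\[
d=Q^2,\qquad M=Q^7,\qquad K=Q^6,\qquad n=Q^{13}\ ,
\]
which explains the exponent $13/6$.

\paragraph{Document structure.}
Section~\ref{sec:related} reviews earlier constructions and the origin of our tools. Section~\ref{sec:model} fixes the notation. In Section~\ref{sec:construction} we state the properties of the host and of the labels, and derive Theorem~\ref{thm:main} from them. Section~\ref{sec:applications} lists two consequences. The host and the labels are built in Section~\ref{sec:tools}, and Section~\ref{sec:discussion} contains open questions.

\section{Previous and related work}\label{sec:related}

Erd\H{o}s and Szekeres~\cite{ES} proved $r(s,t)=O(t^{s-1})$. For $s=4$, the exponent $5/2$ obtained by Spencer~\cite{Spencer} from the local lemma stood until Mattheus and Verstraete~\cite{MV} proved $r(4,t)=\Omega(t^3/\log^4t)$. Brada\v{c}~\cite{Bradac} obtained the exponent $s-1$ for every $s$. The last two proofs start from a graph defined through finite geometry and pass to a random set of vertices.

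On the constructive side, Alon~\cite{Alon} gave triangle-free graphs with exponent $3/2$. The work closest to ours in its goal is that of Kostochka, Pudl\'ak and R\"odl~\cite{KPR}, who obtained the exponents $8/5$, $5/3$ and $2$ for $s=4,5,6$, respectively. Kandasamy, Zhou and Segal~\cite{KZS} recently obtained $7/4$ for $s=5$. Alon and Pudl\'ak~\cite{AP} showed that the constructive exponent tends to infinity with $s$. Its rate of growth was improved by Ihringer and Mattheus~\cite{IM} and by Verbeken~\cite{Verbeken}.

A standard source of explicit bounds is the inequality $\alpha(G)\le\lambda n/d$, valid for a $d$-regular graph whose nontrivial eigenvalues have absolute value at most $\lambda$. If $G$ is $K_4$-free, then $\lambda=\Omega(\sqrt d)$ and $\lambda=\Omega(d^3/n^2)$, see~\cite{KS}. Consequently $\lambda n/d=\Omega(n^{3/5})$. This route therefore cannot give an exponent above $5/3$, even for optimally pseudorandom $K_4$-free graphs, which are the subject of the recent preprint~\cite{K4}.

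Several ideas in our proof come from earlier work. Blow-ups placed on a common vertex set were used, with random placement, by Alon and R\"odl~\cite{AR} and by Hefty, Horn, King and Pfender~\cite{HHKP}. Wigderson and Zuckerman~\cite{WZ} used extractors to build expanding graphs that beat the eigenvalue bound. Classifying a tuple of binary strings by the positions where they first differ is familiar from the stepping-up lemma~\cite{EHR}. Our labels come from a somewhere condenser~\cite{BKSSW,Raz,Zuckerman}, followed by the curve merger of Dvir and Wigderson~\cite{DW}. We analyze the merger by the method of Dvir, Kopparty, Saraf and Sudan~\cite{DKSS}. We give each curve three spare coefficients, and use them to control the spectrum of the blocked pairs.

\section{The model and the problem}\label{sec:model}

The algorithm receives $n$ and has to output an adjacency matrix. The constant $\ep$ is fixed. All other constants, and the degree of the polynomial bounding the running time, may depend on it. Choose a rational $\eta$ with $0<\eta\le\min\{\ep/7,10^{-3}\}$. Choose $\gamma\in(0,1/2)$ whose binary entropy is at most $\eta$.

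Let $N=2^L$ be the least power of two with $N\ge n$. We assume throughout that $L$ is sufficiently large. By the choice of $\gamma$,
\begin{equation}\label{eq:entropy}
\sum_{i\le\gamma L}\binom Li\le N^{\eta}\ .
\end{equation}
We build a graph on $V=\{0,1\}^L$, viewed as the set of leaves of a complete binary tree. The nodes of the tree are the strings $w$ of length at most $L$, and $V_w$ is the set of vertices with prefix $w$. The numbers $0,\dots,L-1$ are called \emph{levels}. For distinct $x,y\in V$, the level $\ell(x,y)$ is the length of their longest common prefix.

Let $q$ be the least prime larger than $2L$, so that $q\le4L$. Let $Q$ be the least power of $q$ with $Q^{13}\ge N$. Thus
\begin{equation}\label{eq:Q}
N\le Q^{13}<q^{13}N\ .
\end{equation}
The set of labels is $W=\F_{Q^2}^3\times\F_Q$, and $|W|=Q^7$. We also regard $W$ as the vector space $\F_q^m$, where $m=7\log_qQ=O(L/\log L)$. All fields used in the paper have size polynomial in $N$, so they can be constructed by exhaustive search.

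A \emph{labeling} is a sequence of maps $h_0,\dots,h_{L-1}\colon V\to W$. A \emph{curve} of degree at most $\Lambda$ is an $m$-tuple $P$ of univariate polynomials over $\F_q$ of degree at most $\Lambda$. It has a value $P(z)\in W$ for each $z\in\F_q$. We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $J$ for an all-ones matrix.

\section{Polynomial-time construction and its analysis}\label{sec:construction}

\subsection{Combinatorial tools}

We need a host graph and a labeling with two properties. The three statements in this subsection are proved in Section~\ref{sec:tools}.

\paragraph{The host graph.}
We describe the host by its adjacency matrix. Loops are allowed.

\begin{lemma}\label{lem:host}
One can compute in polynomial time a symmetric $0/1$ matrix $H$, indexed by $W$, such that:
\begin{enumerate}
\item[(a)] every row has exactly $Q^2$ ones;
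\item[(b)] for distinct $a,a'\in W$ there is at most one $b\in W$ with $H(a,b)=H(a',b)=1$;
\item[(c)] $\|H-Q^{-5}J\|\le3Q$.
\end{enumerate}
\end{lemma}

Two labels $a,a'$ are \emph{close} if they are distinct and $H(a,b)=H(a',b)=1$ for some $b$. Given a labeling, consider distinct vertices $x,y$ and let $\ell=\ell(x,y)$. The pair $x,y$ is \emph{linked} if $H(h_\ell(x),h_\ell(y))=1$. It is \emph{blocked} if at least one of the following holds:
\begin{enumerate}
\item[(B1)] $h_i(x)=h_i(y)$ for some level $i<\ell$;
\item[(B2)] $h_i(x)$ and $h_i(y)$ are close for at least two levels $i<\ell$.
\end{enumerate}

\paragraph{Selective labelings.}
Let $S\subseteq V$. An element $x\in S$ is \emph{crowded at level $\ell$} if more than $N^{2\eta}$ elements $y\in S$ satisfy $h_\ell(y)=h_\ell(x)$. A labeling is \emph{selective} if, for every $S\subseteq V$ with $|S|\le N^{1/2}$, at least half of the elements of $S$ are crowded at fewer than $\gamma L$ levels.

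We identify the levels with the elements $0,\dots,L-1$ of $\F_q$, and put $z_i=L+i-1\in\F_q$ for $1\le i\le L$. These $2L$ field elements are distinct.

\begin{theorem}\label{thm:selective}
There are polynomial-time computable maps $C_1,\dots,C_D\colon V\to W$, with $D=O(1)$, that have the following property. Let $(P_x)_{x\in V}$ be any curves of degree at most $D+2$ such that $P_x(z_i)=C_i(x)$ for all $x\in V$ and $i\le D$. Then the labeling $h_\ell(x)=P_x(\ell)$ is selective.
\end{theorem}

\paragraph{Labelings with low interference.}
A labeling has \emph{low interference} if, for every internal node $w$ and all $X\subseteq V_{w0}$ and $Y\subseteq V_{w1}$, the number of pairs in $X\times Y$ that are both linked and blocked is at most
\begin{equation}\label{eq:interference}
L^2\left(Q^{-11}|X||Y|+QN^{\eta}\sqrt{|X||Y|}\right).
\end{equation}

\begin{theorem}\label{thm:interference}
Given any maps $C_1,\dots,C_D\colon V\to W$ with $D\le L$, one can find in deterministic polynomial time curves $(P_x)_{x\in V}$ of degree at most $D+2$ such that $P_x(z_i)=C_i(x)$ for all $x\in V$ and $i\le D$, and the labeling $h_\ell(x)=P_x(\ell)$ has low interference.
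\end{theorem}

\subsection{Construction of the graph and analysis}

\paragraph{Algorithm constructing the graph.}
The construction is given as Algorithm~\ref{alg}. Each of its steps takes time polynomial in $N$. By Theorems~\ref{thm:selective} and~\ref{thm:interference}, the labeling it computes is selective and has low interference.

\begin{algorithm}[h]
compute the host $H$ of Lemma~\ref{lem:host}\;
compute the maps $C_1,\dots,C_D$ of Theorem~\ref{thm:selective}\;
compute curves $(P_x)_{x\in V}$ for these maps, using Theorem~\ref{thm:interference}\;
$h_\ell(x)\leftarrow P_x(\ell)$ for all vertices $x$ and all levels $\ell$\;
$G\leftarrow$ the empty graph on $V$\;
\ForEach{pair of distinct vertices $x,y$}{
\If{$x,y$ is linked and not blocked}{add the edge $xy$ to $G$\;}
}
\KwRet{$G$}
\caption{Construction of a $K_4$-free graph.\label{alg}}
\end{algorithm}

\begin{lemma}\label{lem:clique}
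The graph $G$ contains no $K_4$.
\end{lemma}

\begin{proof}
Suppose that four vertices form a clique. Let $w$ be their longest common prefix and let $\ell=|w|$. Each of $V_{w0}$ and $V_{w1}$ contains at least one of the four vertices.

\smallskip\noindent
\textsf{Case 1:} Two vertices $x,x'$ lie on one side and two vertices $y,y'$ on the other.

We have $\ell(x,x')>\ell$, and the edge $xx'$ is not blocked. Hence $h_\ell(x)\ne h_\ell(x')$ by (B1). Likewise $h_\ell(y)\ne h_\ell(y')$. The other four pairs have level $\ell$ and are linked. So the distinct labels $h_\ell(x),h_\ell(x')$ have two distinct common neighbors in $H$, contrary to Lemma~\ref{lem:host}(b).

\smallskip\noindent
\textsf{Case 2:} One vertex $x$ lies on one side and three vertices on the other.

Let $\ell'>\ell$ be the length of the longest common prefix of those three. Two of them, say $u$ and $v$, agree in the next bit, and the third one, $y$, differs from them in that bit. Then
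\[
\ell(x,u)=\ell(x,v)=\ell,\qquad \ell(y,u)=\ell(y,v)=\ell',\qquad \ell(u,v)>\ell'\ .
\]
The edge $uv$ is not blocked, so by (B1) the labels of $u$ and $v$ are distinct at both levels $\ell$ and $\ell'$. At level $\ell$ these labels have the common neighbor $h_\ell(x)$. At level $\ell'$ they have the common neighbor $h_{\ell'}(y)$. Hence $uv$ is blocked by (B2), a contradiction.
\end{proof}

\paragraph{Finding an edge in a large set.}
Selectivity gives many levels at which a set has many labels. However, only the level at which two vertices separate can link them. The next lemma finds a node that serves both purposes. Put $K=\lceil Q^6N^{2\eta}\rceil$.

\begin{lemma}\label{lem:split}
Let $S\subseteq V$ and $|S|=\lceil Q^6N^{6\eta}\rceil$. There are an internal node $w$ and sets $X\subseteq S\cap V_{w0}$ and $Y\subseteq S\cap V_{w1}$ with $|X|=|Y|=K$, such that $h_{|w|}$ is injective on $X$ and injective on $Y$.
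\end{lemma}

\begin{proof}
Call a child $w'$ of a node $w$ \emph{rich} if $S\cap V_{w'}$ contains at least $KN^{2\eta}$ elements that are not crowded at level $|w|$. These elements carry at least $K$ distinct labels at that level. It is therefore enough to find a node with two rich children. Suppose there is none. At each internal node, \emph{mark} exactly one child, choosing one that is not rich.

By~\eqref{eq:Q} we have $|S|\le N^{6/13+6\eta+o(1)}\le N^{1/2}$. Let $S'$ be the set of elements of $S$ that are crowded at fewer than $\gamma L$ levels. The labeling is selective, so $|S'|\ge|S|/2$.

For $x\in S'$, walk from the root towards $x$. Stop at the first node $w$ such that the next step leads to the marked child of $w$ and $x$ is not crowded at level $|w|$. If there is no such node, stop at the leaf $x$. Marked children are not rich, so at most $KN^{2\eta}$ elements stop at any one node.

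Before it stops, the walk enters marked children only at levels where $x$ is crowded, hence fewer than $\gamma L$ times. A node is determined by its depth and by the set of levels at which the path to it enters a marked child. By~\eqref{eq:entropy}, there are at most $(L+1)N^\eta$ nodes at which some element stops. Therefore
\[
\tfrac12Q^6N^{6\eta}\le|S'|\le(L+1)N^{\eta}\cdot KN^{2\eta}\le2(L+1)Q^6N^{5\eta}\ ,
\]
which is false for large $L$.
\end{proof}

\begin{lemma}\label{lem:independent}
Every set $S$ of $\lceil Q^6N^{6\eta}\rceil$ vertices contains an edge of $G$.
\end{lemma}

\begin{proof}
Take $w,X,Y$ from Lemma~\ref{lem:split} and let $\ell=|w|$. Every pair in $X\times Y$ has level $\ell$. Since $h_\ell$ is injective on each side, the number of linked pairs equals the number of ones of $H$ in $h_\ell(X)\times h_\ell(Y)$. By Lemma~\ref{lem:host}(c), this number is at least $Q^{-5}K^2-3QK$. Subtracting~\eqref{eq:interference}, we see that the number of edges between $X$ and $Y$ is at least
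\[
QK\left(\frac{K}{Q^6}\Bigl(1-\frac{L^2}{Q^6}\Bigr)-3-L^2N^{\eta}\right)
\ \ge\ QK\left(\tfrac12N^{2\eta}-3-L^2N^\eta\right)\ >\ 0\ .\qedhere
\]
\end{proof}

To obtain Theorem~\ref{thm:main}, output the subgraph of $G$ induced by the first $n$ vertices. It is $K_4$-free by Lemma~\ref{lem:clique}. By Lemma~\ref{lem:independent}, inequality~\eqref{eq:Q} and $N<2n$, its independence number is at most
\[
Q^6N^{6\eta}\le q^6(2n)^{6/13+6\eta}\le n^{6/13+7\eta}\le n^{6/13+\ep}\ .
\]

\section{Applications}\label{sec:applications}

\paragraph{Constructive Ramsey bounds.}
Fix $\delta\in(0,1)$ and take $\ep>0$ with $(13/6-\delta)(6/13+\ep)<1$. For large $t$, apply Theorem~\ref{thm:main} with $n=\lceil t^{13/6-\delta}\rceil$. In time polynomial in $t$ we obtain a graph witnessing $r(4,t)>t^{13/6-\delta}$. Together with the upper bound of~\cite{ES}, this is a constructive proof that the ratio $r(4,t)/r(3,t)$ grows polynomially in $t$.

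\paragraph{Chromatic number.}
Every color class of a proper coloring is an independent set. Hence the $K_4$-free graphs of Theorem~\ref{thm:main} have chromatic number at least $n^{7/13-\ep}$. In comparison, every triangle-free graph can be colored with $O(\sqrt n)$ colors, by repeatedly removing a largest independent set.

\section{Constructions of combinatorial tools}\label{sec:tools}

\subsection{Construction of the host graph}

We use a Cayley sum graph together with the following estimate.

\begin{fact}[Weil's bound, {\cite[Theorem 5.38]{LN}}]\label{fact:weil}
Let $\psi$ be a nontrivial additive character of a finite field $\F$, and let $f\in\F[t]$ have degree $e\ge1$ coprime to $|\F|$. Then $\bigl|\sum_{t\in\F}\psi(f(t))\bigr|\le(e-1)|\F|^{1/2}$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:host}]
Let $\Tr$ be the trace from $\F_{Q^2}$ to $\F_Q$, and define
\[
\Gamma=\{(t,t^2,t^3,\Tr(t^4)):t\in\F_{Q^2}\}\subseteq W\ .
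\]
Put $H(a,b)=1$ if $a+b\in\Gamma$, and $H(a,b)=0$ otherwise. Property (a) is immediate.

For (b), let $a+b$ and $a'+b$ be the points of $\Gamma$ with parameters $t$ and $t'$. Then $t\ne t'$, and $a-a'$ determines both $t-t'$ and $t^2-t'^2$. It therefore determines $t+t'$. The characteristic is odd, so $t$ is determined, and so is $b$.

For (c), let $\chi$ be an additive character of $W$. Then $H\chi=\bigl(\sum_{g\in\Gamma}\chi(g)\bigr)\overline\chi$. The characters form an orthogonal basis, so $\|H-Q^{-5}J\|$ is the maximum of $|\sum_{g\in\Gamma}\chi(g)|$ over nontrivial $\chi$. Each such sum has the form
\[
\sum_{t\in\F_{Q^2}}\psi(c_1t+c_2t^2+c_3t^3+c_4t^4)\ ,
\]
where $\psi$ is the canonical additive character of $\F_{Q^2}$, and $c_1,c_2,c_3\in\F_{Q^2}$ and $c_4\in\F_Q$ are not all zero. Since $q>4$, Fact~\ref{fact:weil} bounds its absolute value by $3Q$.
\end{proof}

\subsection{Construction of selective labelings}

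We first build a constant number of maps, one of which nearly preserves the size of any given set. We then show that curves through their values give a selective labeling.

\paragraph{Somewhere condenser.}
A distribution has \emph{min-entropy} at least $k$ if every value has probability at most $2^{-k}$. The following statement is the constant-seed somewhere condenser of~\cite{BKSSW,Raz,Zuckerman}, with the output rate and the error fixed to convenient constants.

\begin{fact}\label{fact:condenser}
For every constant $\delta>0$ and all large $L$ there are maps $Z_1,\dots,Z_{D_0}\colon\{0,1\}^L\to\{0,1\}^b$, computable in time polynomial in $L$, with $D_0=O(1)$ and $b=\Omega(L)$, such that the following holds. If $U$ has min-entropy at least $\delta L$, then $(Z_1(U),\dots,Z_{D_0}(U))$ is within statistical distance $1/4$ of a convex combination of distributions, each of which has a coordinate of min-entropy at least $0.95b$.
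\end{fact}

\begin{lemma}\label{lem:somewhere}
There are polynomial-time computable maps $C_1,\dots,C_D\colon V\to W$, with $D=O(1)$, such that every $S\subseteq V$ with $|S|\le N^{1/2}$ satisfies $\max_i|C_i(S)|\ge N^{-\eta}|S|$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:condenser} with $\delta=\eta/2$, and put $\theta=4\cdot2^{-0.95b}$. For $F\subseteq V$, call $x\in F$ \emph{$i$-light in $F$} if at most $\theta|F|$ elements $y\in F$ satisfy $Z_i(y)=Z_i(x)$.

\smallskip\noindent
\textsf{Claim:} If $|F|\ge N^{\delta}$, then at least half of the elements of $F$ are $i$-light in $F$ for some $i$.

Let $U$ be uniform on $F$. Let $B_i$ be the set of values that $Z_i(U)$ takes with probability above $\theta$, so $|B_i|\le1/\theta$. A distribution of min-entropy at least $0.95b$ gives $B_i$ probability at most $1/4$. By Fact~\ref{fact:condenser}, the probability that $Z_i(U)\in B_i$ for all $i$ is at most $1/4+1/4$. This proves the claim.~$\blacksquare$

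\smallskip
For a set $F$ of size $\lceil N^\delta\rceil$, the claim implies $\theta|F|\ge1$. Hence $0.95b\le\delta L+3$, and so $b\le0.001L$. Put $T=\lfloor0.53L/b\rfloor$. Then $T=O(1)$ and $0.529L\le Tb\le0.53L$. In particular,
\[
\theta^T\le4^T2^{-0.5025L}\le N^{-1/2}
\qquad\text{and}\qquad
2^{Tb}\le N^{7/13}\le|W|\ .
\]
Let $C_1,\dots,C_D$ be all the $D=D_0^T$ concatenations $(Z_{i_1},\dots,Z_{i_T})$, composed with a fixed injection of $\{0,1\}^{Tb}$ into $W$.

Given $S$, we find indices $i_1,\dots,i_T$ and sets $S=S_0\supseteq S_1\supseteq\dots\supseteq S_T$ with two properties. First, $|S_j|\ge(2D_0)^{-j}|S|$. Second, every fiber of $(Z_{i_1},\dots,Z_{i_j})$ on $S_j$ has size at most $\max\{N^\delta,\theta^j|S|\}$. Both are trivial for $j=0$, where the only fiber is $S$.

Suppose that $S_j$ has been found. Say that an index $i$ \emph{suits} $x\in S_j$ if the fiber $F$ containing $x$ has size less than $N^\delta$, or if $x$ is $i$-light in $F$. By the claim, at least half of the elements of $S_j$ are suited by some index. So a single index $i_{j+1}$ suits at least $|S_j|/(2D_0)$ elements. These elements form a set $S_{j+1}$ with both properties.

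Since $\theta^T|S|\le1$, the fibers on $S_T$ have size at most $N^{\delta}$. The image of $S_T$ therefore has at least $(2D_0)^{-T}N^{-\eta/2}|S|\ge N^{-\eta}|S|$ elements.
\end{proof}

\paragraph{Curves that often meet a small set.}
The next lemma is a form of the Kakeya theorem for curves from~\cite{DKSS}; closely related estimates appear in~\cite{EOT}. We include a proof for completeness.

A polynomial $R$ has \emph{multiplicity} at least $\mu$ at a point if all its Hasse derivatives of order less than $\mu$ vanish there. We use three standard properties, all proved in~\cite{DKSS}. Taking a Hasse derivative of order $j$ lowers the multiplicity by at most $j$. The multiplicity of $R\circ P$ at $z$ is at least that of $R$ at $P(z)$. Finally, if $R\ne0$ has $m$ variables, then its multiplicities over $\F_q^m$ sum to at most $q^{m-1}\deg R$.

\begin{lemma}\label{lem:kakeya}
Let $A,B\subseteq\F_q^m$, let $\Lambda\ge1$ and let $0<\tau\le1$. Suppose that every $a\in A$ is a value of some curve $P$ of degree at most $\Lambda$ such that $P(z)\in B$ for at least $\tau q$ elements $z\in\F_q$. Then
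\[
|A|\le2m\ln q\cdot(1+\Lambda/\tau)^m\,|B|\ .
\]
\end{lemma}

\begin{proof}
First let $A=\F_q^m$. For a positive integer $u$, put $e=uq-1$ and $\mu=\lceil u(1+\Lambda/\tau)\rceil$. Suppose that $|B|\binom{\mu+m-1}{m}<\binom{e+m}{m}$. By counting linear conditions, there is a nonzero polynomial $R$ of degree at most $e$ with multiplicity at least $\mu$ at every point of $B$.

Let $R'$ be a Hasse derivative of $R$ of order less than $u$, and let $P$ be one of the given curves. The polynomial $R'\circ P$ has degree less than $\Lambda uq$. It has at least $\tau q(\mu-u)\ge\Lambda uq$ zeros, counted with multiplicity, so it is identically zero. Thus $R$ has multiplicity at least $u$ at every point of $\F_q^m$. This gives $uq^m\le eq^{m-1}$, a contradiction. Hence $|B|\ge\binom{e+m}{m}/\binom{\mu+m-1}{m}$ for every $u$. Letting $u\to\infty$, we obtain
\begin{equation}\label{eq:kakeya}
|B|\ge q^m(1+\Lambda/\tau)^{-m}\ .
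\end{equation}

Now let $A$ be any nonempty set, and put $j=\lfloor(q^m/|A|)\,m\ln q\rfloor+1$. The expected number of points missed by $j$ independent random translates of $A$ is $q^m(1-|A|/q^m)^j<1$. So some $j$ translates of $A$ cover $\F_q^m$. A translate of a curve is a curve with the same degree bound. Therefore~\eqref{eq:kakeya} applies to the union of the corresponding translates of $B$, and gives $j|B|\ge q^m(1+\Lambda/\tau)^{-m}$. Since $j\le2(q^m/|A|)\,m\ln q$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selective}]
Take the maps from Lemma~\ref{lem:somewhere}, any curves as in the statement, and a set $S$ with $|S|\le N^{1/2}$. Let $B$ be the set of labels that, at some level, are given to more than $N^{2\eta}$ elements of $S$. Then $|B|\le LN^{-2\eta}|S|$.

Let $S^*$ be the set of elements of $S$ that are crowded at $\gamma L$ or more levels. For $x\in S^*$ we have $P_x(z)\in B$ for at least $\gamma L\ge\gamma q/4$ elements $z$. Moreover, $C_i(x)$ is a value of $P_x$ for each $i$. Apply Lemma~\ref{lem:kakeya} with $A=C_i(S^*)$, $\Lambda=D+2$ and $\tau=\gamma/4$. As $\Lambda/\tau=O(1)$ and $m=O(L/\log L)$, we get $|C_i(S^*)|\le N^{o(1)}|B|$ for every $i$. By Lemma~\ref{lem:somewhere},
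\[
|S^*|\le N^{\eta}\max_i|C_i(S^*)|\le N^{-\eta+o(1)}|S|\le|S|/2\ .\qedhere
\]
\end{proof}

\subsection{Construction of labelings with low interference}

We cover the pairs that are linked and blocked by a few matrices, each sampled from a tensor product. We bound the norms of these matrices for random curves, and then remove the randomness.

\paragraph{Two tensor products.}
By Lemma~\ref{lem:host}(a) and (b), the matrix $E=H^2-Q^2\,\Id$ is the $0/1$ matrix of the closeness relation. Its row sums are $Q^4-Q^2$. Define
\[
\kappa_1=H\otimes\Id\ \text{ on }\Omega_1=W^2,
\qquad
\kappa_2=H\otimes E\otimes E\ \text{ on }\Omega_2=W^3\ .
\]
Both are symmetric $0/1$ matrices with constant row sums. Let $\rho_c$ be the fraction of ones in $\kappa_c$. We claim that, for $c\in\{1,2\}$,
\begin{equation}\label{eq:kernel}
\rho_c\le Q^{-11}
\qquad\text{and}\qquad
\|\kappa_c-\rho_cJ\|\le3Q^{-12}|\Omega_c|\ .
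\end{equation}
For $c=1$ we have $\rho_1=Q^{-12}$, and the norm is at most the row sum $\rho_1|\Omega_1|$. For $c=2$ we have $\rho_2\le Q^{2+4+4}/Q^{21}=Q^{-11}$. On vectors orthogonal to the constants, $H$ has norm at most $3Q$, and so $E$ has norm at most $8Q^2$. For each of these two matrices, the bound is at most $3/Q$ times its row sum. Hence the same holds for their tensor product, that is, $\|\kappa_2-\rho_2J\|\le(3/Q)\rho_2|\Omega_2|$. This proves~\eqref{eq:kernel}.

\paragraph{Sampling rows and columns.}
We use the matrix Chernoff bound in the following form.

\begin{fact}[Tropp~\cite{Tropp}]\label{fact:chernoff}
Let $M_1,M_2,\dots$ be finitely many independent random positive semidefinite matrices of dimension $\nu$, each of norm at most $R$. If $\sigma\ge6\,\|\sum_i\Ex M_i\|$, then $\|\sum_iM_i\|\ge\sigma$ with probability at most $\nu\,2^{-\sigma/R}$.
\end{fact}

\begin{lemma}\label{lem:sampling}
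Let $c\in\{1,2\}$, and let $U,U'$ be disjoint subsets of $V$. For $x\in U\cup U'$, choose $\omega_x\in\Omega_c$ independently and uniformly. Define a matrix $A$ on $U\times U'$ by $A(x,y)=\kappa_c(\omega_x,\omega_y)-\rho_c$. Then $\|A\|\le3LQ$ with probability at least $1-2^{-L^2/2}$.
\end{lemma}

\begin{proof}
We omit the index $c$ and write $\bar\kappa=\kappa-\rho J$. Note that $|\Omega|\le Q^{21}\le N^2$.

First choose $\omega_y$ for all $y\in U'$. Let $g_y$ be column $\omega_y$ of $\bar\kappa$, divided by $|\Omega|^{1/2}$. By~\eqref{eq:kernel} and $N\le Q^{13}$,
\[
\|g_y\|^2=\rho(1-\rho)\le Q^{-11},
\qquad
\Bigl\|\sum_{y}\Ex\,g_yg_y^{\top}\Bigr\|=|U'|\,\frac{\|\bar\kappa\|^2}{|\Omega|^2}\le9Q^{-11}\ .
\]
The Gram matrix $\Sigma=(\langle g_y,g_{y'}\rangle)_{y,y'\in U'}$ has the same norm as $\sum_yg_yg_y^\top$. So Fact~\ref{fact:chernoff} gives
\begin{equation}\label{eq:gram}
\|\Sigma\|\le L^2Q^{-11}\ ,
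\end{equation}
except with probability at most $N^22^{-L^2}$. Next, for a fixed $\omega\in\Omega$, the sum $\sum_y\kappa(\omega,\omega_y)$ has mean at most $N\rho\le Q^2$. Fact~\ref{fact:chernoff} in dimension one and a union bound give
\begin{equation}\label{eq:rows}
\sum_{y}\kappa(\omega,\omega_y)\le6Q^2\quad\text{for all }\omega\in\Omega\ ,
\end{equation}
except with probability at most $N^22^{-6Q^2}$.

Fix an outcome satisfying~\eqref{eq:gram} and~\eqref{eq:rows}, and now choose $\omega_x$ for all $x\in U$. The rows $a_x$ of $A$, written as column vectors, are independent and satisfy $\Ex\,a_xa_x^\top=\Sigma$. Hence
\[
\|a_x\|^2\le6Q^2+N\rho^2\le7Q^2,
\qquad
\Bigl\|\sum_x\Ex\,a_xa_x^\top\Bigr\|\le NL^2Q^{-11}\le L^2Q^2\ .
\]
By Fact~\ref{fact:chernoff}, $\|A\|^2=\|\sum_xa_xa_x^\top\|\le7L^2Q^2$, except with probability at most $N2^{-L^2}$. The three failure probabilities sum to less than $2^{-L^2/2}$.
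\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interference}]
Let $P_x^0$ be the curve of degree less than $D$ with $P_x^0(z_i)=C_i(x)$ for all $i\le D$. Given a triple $\xi_x=(\xi_{x,0},\xi_{x,1},\xi_{x,2})\in W^3$ for each vertex $x$, put
\[
P_x(z)=P_x^0(z)+(\xi_{x,0}+\xi_{x,1}z+\xi_{x,2}z^2)\prod_{i=1}^D(z-z_i),
\qquad h_\ell(x)=P_x(\ell)\ .
\]
These curves have the required degree and the required values at $z_1,\dots,z_D$. The product does not vanish at any level. So, if $\xi_x$ is uniform, then the labels of $x$ at any three distinct levels are independent and uniform.

Let $w$ be an internal node and $\ell=|w|$. For levels $i<\ell$, and for pairs of levels $i<j<\ell$, define matrices on $V_{w0}\times V_{w1}$ by
\begin{align*}
A_{w,i}(x,y)&=H\bigl(h_\ell(x),h_\ell(y)\bigr)\,\Id\bigl(h_i(x),h_i(y)\bigr)-\rho_1\ ,\\
A_{w,i,j}(x,y)&=H\bigl(h_\ell(x),h_\ell(y)\bigr)\,E\bigl(h_i(x),h_i(y)\bigr)\,E\bigl(h_j(x),h_j(y)\bigr)-\rho_2\ .
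\end{align*}
We call them \emph{test matrices}. Each node has at most $L^2$ of them, so there are at most $NL^2$ in total. Put $k=\lceil2/\eta\rceil$. Call a choice of $(\xi_x)_{x\in V}$ \emph{good} if every test matrix $A$ satisfies
\begin{equation}\label{eq:test}
\tr\bigl((AA^\top)^k\bigr)\le(QN^\eta)^{2k}\ .
\end{equation}

\smallskip\noindent
\textsf{Claim 1:} A good choice gives a labeling with low interference.

By~\eqref{eq:test}, every test matrix has norm at most $QN^\eta$. Let $X\subseteq V_{w0}$ and $Y\subseteq V_{w1}$. A pair that is linked and blocked is a $1$-entry of one of the $0/1$ matrices $A_{w,i}+\rho_1J$ and $A_{w,i,j}+\rho_2J$. By~\eqref{eq:kernel}, each of these matrices has at most $Q^{-11}|X||Y|+QN^\eta\sqrt{|X||Y|}$ ones in $X\times Y$. Summing over the test matrices of $w$ gives~\eqref{eq:interference}.~$\blacksquare$

\smallskip\noindent
\textsf{Claim 2:} If the triples $\xi_x$ are uniform and $2k$-wise independent, then the choice is good with positive probability.

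The trace in~\eqref{eq:test} is a sum of products, each depending on the triples of at most $2k$ vertices. Its expectation is therefore the same as under full independence, and in that case Lemma~\ref{lem:sampling} applies to $A$. The trace is at most $N\|A\|^{2k}$, and $\|A\|\le N$ always holds. Since $k$ is a constant,
\[
\Ex\,\tr\bigl((AA^\top)^k\bigr)\le N\bigl((3LQ)^{2k}+N^{2k}2^{-L^2/2}\bigr)\le2N(3LQ)^{2k}\ .
\]
By Markov's inequality and $2k\eta\ge4$, a given test matrix violates~\eqref{eq:test} with probability at most $2(3L)^{2k}N^{-3}$. The sum of these probabilities over at most $NL^2$ test matrices is less than $1$.~$\blacksquare$

\smallskip
It remains to find a good choice. Identify $W^3$ with the field of order $Q^{21}\ge N$, and identify $V$ with a subset of this field. If $f$ is a uniformly random polynomial of degree less than $2k$ over the field, then the values $\xi_x=f(x)$ are uniform and $2k$-wise independent. There are $Q^{42k}=N^{O(1/\eta)}$ such polynomials. The algorithm tries all of them. For each one it checks~\eqref{eq:test} for all test matrices, which can be done exactly in polynomial time because $\eta$ and all matrix entries are rational. By Claim~2 some polynomial passes, and by Claim~1 its labeling has low interference.
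\end{proof}

\section{Discussion of results and open directions}\label{sec:discussion}

The main remaining question is whether the constructive exponent for $r(4,t)$ can be raised from $13/6$ to the optimal value $3$. A smaller step would be to use a denser host. A $C_4$-free host on $M$ vertices can have degree about $M^{1/2}$, for which the relations $K=M/\sqrt d$ and $n=KM$ correspond to the exponent $7/3$. We stop at degree $M^{2/7}$, because beyond it our spectral bound on the blocked pairs exceeds the number of available links.

A second question concerns the notion of explicitness. Our algorithm searches a space of size polynomial in $n$, and the degree of that polynomial depends on $\ep$. It would be interesting to get an exponent above $2$ with adjacency decidable in time polylogarithmic in $n$ and no preliminary search. For this it would suffice to give a direct algebraic choice of the triples $\xi_x$ that satisfies~\eqref{eq:test}.

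\end{document}
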